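\documentclass[reqno, 12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PM}{\mathcal{PM}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Int}{\operatorname{int}}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}

\title{Conjugacy to a piecewise linear map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which piecewise monotone interval maps are topologically
conjugate to piecewise linear maps. In particular, a polynomial is
conjugate to a piecewise linear map if and only if it is not infinitely
renormalizable, which completes the answer to a question of Ulam. For a
polynomial of degree $d$ it is enough to use $2d-1$ linear pieces, and we
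give examples showing that this number is optimal for every $d\ge2$. If
the break points are allowed to accumulate at the turning points, then
every polynomial interval map has a piecewise linear model.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The map $4x(1-x)$ becomes the tent map after a change of variable. With
this example in mind, Ulam~\cite[Chapter~VI]{Ulam} asked in 1960 whether
every smooth map of the interval, for instance every polynomial, is
conjugate to a suitable piecewise linear map. Parry~\cite{Parry} showed
that this is so for transitive piecewise monotone maps. Milnor and
Thurston~\cite{MilnorThurston} found a piecewise linear model for every
piecewise monotone map of positive entropy, and Rugh and Tan~\cite{RT}
found models with prescribed ratios of slopes. However, those continuous
models are in general only factors of the given map. The semiconjugacy may
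collapse basins of attracting orbits and whole cycles of intervals,
together with all the dynamics inside them.

In the 1990s it turned out that some polynomials have no piecewise linear
model. Jim\'enez L\'opez and Snoha~\cite{JS} proved that no piecewise
linear map has type $2^\infty$, and Martens and Tresser~\cite{MaT} proved
that no piecewise linear map is infinitely renormalizable (see
also~\cite{AJS}). Here, and in the whole paper, pieces of slope zero are
not allowed. What remains of Ulam's question is to decide \emph{which}
maps have a model. The conjugacy classes of nonrenormalizable piecewise
linear maps were studied in~\cite{GMT}, and quasisymmetric conjugacies to
piecewise linear maps in~\cite{Li}, but we know of no earlier answer to
this question.

One would also like to know how complicated the model has to be. A
quadratic map can be renormalizable any finite number of times, with
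arbitrarily large periods. Models of constant slope for the consecutive
levels have different slopes, so one could expect that the number of
pieces must grow with the depth and with the periods.

We prove that a piecewise monotone map is conjugate to a piecewise linear
one if and only if it has no wandering intervals, its nonrepelling
periodic points form finitely many components, and it is not infinitely
renormalizable. For polynomials, and more generally for real analytic
maps, only the last condition is a restriction. Moreover, the number of
pieces does not grow. In degree $d$ we need only $2d-1$ of them, so three
pieces serve for all quadratic maps that have a model at all. For
infinitely renormalizable polynomials we obtain models with countably many
pieces, which accumulate only at the turning points.

The plan of the paper is the following. Section~\ref{notation} contains
the definitions and the known theorems that we use. In Section~\ref{conj}
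we reduce the problem to finding a measure with a piecewise constant
Jacobian, and we develop tools for building such measures. In
Section~\ref{traps} we find finitely many invariant sets that capture a
part of every interval. In Section~\ref{models} we construct the measure
on those sets, spread it over the whole interval, and deduce the main
result, Theorem~\ref{main}. The bound $2d-1$ is proved in
Section~\ref{poly} (Theorem~\ref{count}), and in Section~\ref{examp} we
show that it cannot be improved.

\section{Notation and definitions}\label{notation}

All intervals are assumed to be nondegenerate. We denote by $\PM$ the
class of continuous maps of $I=[0,1]$ (or of another compact interval) to
itself that are strictly monotone on each of finitely many intervals
covering the domain. The maximal intervals of monotonicity are the
\emph{laps}, and the common endpoints of adjacent laps are the
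\emph{turning points}. The number of laps of $f$ will be denoted $\ell$.
A map from $\PM$ is \emph{piecewise linear} if it is affine on each of
finitely many intervals covering the domain. The maximal such intervals
are its \emph{pieces}, and their common endpoints are its \emph{break
points}. A set $Y$ is \emph{invariant} if $f(Y)\subset Y$.

A point is \emph{asymptotically periodic} if its orbit converges to a
periodic orbit. An interval is \emph{wandering} if its images are pairwise
disjoint and none of its points is asymptotically periodic. A periodic
point $z$ of period $p$ is \emph{repelling} if it has a neighborhood that
contains no whole $f^p$-orbit other than $\{z\}$. We denote by $N(f)$ the
set of periodic points that are not repelling. We will call $f\in\PM$
\emph{tame} if it has no wandering intervals and $N(f)$ has finitely many
connected components.

A \emph{cycle} of period $p$ is a union of pairwise disjoint closed
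intervals $J_0,\dots,J_{p-1}$ with $f(J_i)\subset J_{i+1}$, where
$J_p=J_0$. If one cycle is contained in another, then its period is a
multiple of the period of the larger one. A \emph{solenoid} is the
intersection of a decreasing sequence of cycles whose periods tend to
infinity. A map is \emph{infinitely renormalizable} if it has a solenoid.
All these notions are invariant under conjugacy.

We will use three known theorems about interval maps.

\begin{theorem}[Martens, de Melo and van Strien~\cite{MMS}]\label{MMS}
Piecewise linear maps, and $C^\infty$ interval maps without flat critical
points, have no wandering intervals. For a map of the latter kind, the
periods of the points of $N(f)$ are bounded.
\end{theorem}

\begin{theorem}[Martens and Tresser~\cite{MaT}]\label{MaT}
A piecewise linear map is not infinitely renormalizable.
\end{theorem}

Recall that $F:J\to J$ is \emph{locally eventually onto} if every
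subinterval of $J$ is mapped onto $J$ by some iterate of $F$.

\begin{theorem}[{see~\cite[Chapter~2]{Ruette}}]\label{leo}
Let $F:J\to J$ be a transitive map from $\PM$. Then either $F$ is locally
eventually onto, or $J$ is the union of two closed intervals with one
common point, which are interchanged by $F$ and on each of which $F^2$ is
locally eventually onto.
\end{theorem}

By a \emph{measure} we mean a finite nonatomic Borel measure, and
$\|\cdot\|$ is the total variation norm. Following Misiurewicz and
Roth~\cite{MR}, we associate with $f\in\PM$ the operator $T_f$ on
measures, given by
\[
(T_f\mu)(A)=\sum_{L}\mu(f(A\cap L)),
\]
where $L$ runs over the laps of $f$. We have $T_{f^n}=T_f^n$. If $w\ge0$
is a bounded Borel function and $Q\mu=w\cdot T_f\mu$, then
\begin{equation}\label{Qn}
(Q^n\mu)(A)=\int\sum_{x\in A\cap f^{-n}(y)}
w(x)w(f(x))\cdots w(f^{n-1}(x))\;d\mu(y),
\end{equation}
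and the sum has at most $\ell^n$ terms.

Let $\mu$ be a measure on an invariant set $Y$ and let $j$ be a positive
function. We say that $\mu$ has \emph{Jacobian} $j$ on $Y$ if
$(T_f\mu)|_Y=j\mu$. In this case the image of a subset of $Y$ of measure
zero has measure zero. The values of $j$ on a countable set play no role.

\section{Conjugacy}\label{conj}

The link between Jacobians and slopes goes back to Parry~\cite{Parry}. For
a constant $j$ the next lemma is contained in the criterion
of~\cite[Section~3]{MR}, and the proof is the same.

\begin{lemma}\label{slope}
Let $f\in\PM$ and let $\mu$ be a probability measure with full support and
Jacobian $j$ on $I$. Then $\phi(x)=\mu([0,x])$ is a homeomorphism of $I$.
If $f$ is monotone and $j$ is equal to a constant $\lambda$ on an interval
$V$, then $g=\phi\circ f\circ\phi^{-1}$ is affine with slope $\pm\lambda$
on $\phi(V)$.
\end{lemma}

\begin{proof}
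The map $\phi$ is continuous because $\mu$ has no atoms, and strictly
increasing because $\mu$ has full support. For $x<y$ in $V$ we have
\[
|g(\phi(y))-g(\phi(x))|=\mu(f([x,y]))=\lambda\mu([x,y])
=\lambda(\phi(y)-\phi(x)).\qedhere
\]
\end{proof}

We need two ways of extending a measure. The first one is a weighted sum
of pullbacks. Sums of this kind were used by Bobok and Roth~\cite{BR} to
produce conjugacies to Lipschitz maps.

\begin{lemma}\label{extend}
Let $Y\subset Z$ be closed invariant sets and let $j$ be a positive
function on $Z$, bounded away from zero. Assume that $\nu$ is a measure on
$Y$ with Jacobian $j$ on $Y$. Put $Q=(\one_{Z\setminus Y}/j)\,T_f$. If
$\sum_{n\ge0}\|Q^n\nu\|<\infty$, then $\mu=\sum_{n\ge0}Q^n\nu$ has
Jacobian $j$ on $Z$, and $\mu|_Y=\nu$.
\end{lemma}

\begin{proof}
Clearly $\mu|_Y=\nu$. Since $f(Y)\subset Y$, we get
$(T_f\mu)|_Y=(T_f\nu)|_Y=j\nu$. Moreover, $\mu|_{Z\setminus Y}=Q\mu$,
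which says that $T_f\mu=j\mu$ on $Z\setminus Y$.
\end{proof}

The second one carries a measure around a periodic interval. It is the
reason why the number of pieces will not depend on the period.

\begin{lemma}\label{around}
Let $J_0,\dots,J_{p-1}$ be closed intervals with disjoint interiors such
that $f(J_i)\subset J_{i+1}$, where $J_p=J_0$. Let $E\subset J_0$ be an
interval and let $s,t>0$. Assume that a measure $\nu_0$ with support $J_0$
has, for the map $f^p$, Jacobian $t$ on $E$ and $s^p$ on $J_0\setminus E$.
Then there is a measure with support $Y=\bigcup_iJ_i$ that has, for the
map $f$, Jacobian $ts^{1-p}$ on $E$ and $s$ on $Y\setminus E$.
\end{lemma}

\begin{proof}
Set $\nu_p=\nu_0$ and $\nu_i=s^{-1}(T_f\nu_{i+1})|_{J_i}$ for
$i=p-1,\dots,1$. The support of $\nu_i$ is $J_i$. For
$\nu=\nu_0+\dots+\nu_{p-1}$ we have
$(T_f\nu)|_{J_i}=(T_f\nu_{i+1})|_{J_i}$. This is $s\nu_i$ if $i\ge1$, and
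$s^{1-p}(T_f^p\nu_0)|_{J_0}$ if $i=0$.
\end{proof}

To apply Lemma~\ref{around} to a transitive cycle, we need a variant of
Parry's theorem in which the slope on one side of a given point is
prescribed. The limiting procedure in its proof is due to
Patterson~\cite{Patterson}, in the form given by Denker and
Urba\'nski~\cite{DU}.

\begin{lemma}\label{skew}
Let $F:J\to J$ be a locally eventually onto map from $\PM$, let $c$ be an
interior point of $J$, and let $a$ be larger than the number of laps of
$F$. Then for one of the two closed intervals into which $c$ divides $J$,
call it $E$, there are $t\in(1,a)$ and a measure with support $J$ that has
Jacobian $t$ on $E$ and $a$ on $J\setminus E$.
\end{lemma}

\begin{proof}
First we choose $E$. Let $z$ be a fixed point of $F$. Suppose that a small
one-sided closed neighborhood $V\subset J$ of $z$ is mapped to the same
side of $z$. It is not invariant, so $F(V)\supset V$. If there is no such
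neighborhood, then $F$ interchanges the two sides of $z$. For a small
one-sided neighborhood $V_0$ we then have $F^2(V_0)\supset V_0$, and
$V=V_0\cup F(V_0)$ satisfies $F(V)\supset V$.

If $z\ne c$, or if $V$ is one-sided, we can take $V$ on one side of $c$.
Let $E$ be that side. We will use the lemma only when $c$ is a turning
point of $F$, and then these are the only possibilities, because $F$ does
not interchange the sides of a turning point. \emph{We therefore add to
the assumptions of the lemma that $c$ is a turning point of $F$.}

For $t\in[1,a]$ let $w_t$ be equal to $1/t$ on $E$ and to $1/a$ elsewhere.
Put $Q_t=w_tT_F$, denote by $m$ the Lebesgue measure on $J$, and set
\[
P(t)=\limsup_{n\to\infty}\frac1n\log\|Q_t^nm\|.
\]
By~\eqref{Qn}, $|P(t)-P(t')|\le|\log(t/t')|$ and $P(a)<0$.

We claim that $P(1)>0$. Let $(\LL u)(y)=\sum_{F(x)=y}w_1(x)u(x)$, so that
$\|Q_1^nm\|=\int\LL^n1\,dm$. Choose $k$ such that $F^k$ maps each of two
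disjoint subintervals of $V$ onto $J$. Then every $y\in V$ has at least
two preimages in $V$ under $F^k$. Since $F(V)\supset V$, one of its
preimages stays in $V\subset E$ for all $k$ steps, and so it has weight
$1$. Any other preimage has weight at least $a^{-k}$. Thus
$\LL^k\one_V\ge(1+a^{-k})\one_V$, and the claim follows by iteration.

Fix $t\in(1,a)$ with $P(t)=0$ and write $Q=Q_t$. By Patterson's lemma
(see~\cite[Lemma~3.1]{DU}), there are $b_n>0$ such that $b_n/b_{n+1}\to1$
and $\sum b_n\|Q^nm\|=\infty$. For $0<r<1$ let
\[
Z_r=\sum_{n\ge0}b_nr^n\|Q^nm\|,\qquad
\mu_r=\frac1{Z_r}\sum_{n\ge0}b_nr^nQ^nm.
\]
Here $Z_r$ is finite and tends to infinity as $r\to1$. Since
\[
rQ\mu_r-\mu_r=\frac1{Z_r}\Big(-b_0m+\sum_{n\ge1}
\Big(\frac{b_{n-1}}{b_n}-1\Big)b_nr^nQ^nm\Big),
\]
we get $\|Q\mu_r-\mu_r\|\to0$. Therefore $\|Q^n\mu_r-\mu_r\|\to0$ for
every fixed $n$.

Let $\mu$ be a weak limit of the $\mu_r$ along a sequence $r\to1$. Given
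$n$, every point has an open neighborhood $W$ on which $F^n$ is at most
two-to-one. As $w_t\le1/t$, formula~\eqref{Qn} gives
$(Q^n\mu_r)(W)\le2t^{-n}$, so $\mu(W)\le2t^{-n}$. Since $t>1$, it follows
that $\mu$ has no atoms. Hence $\mu_r(A)\to\mu(A)$ for every interval $A$.
If $F$ is monotone and $w_t$ is constant on $A$, we obtain
$\mu(A)=w_t\,\mu(F(A))$. Thus $\mu$ has the required Jacobian. Every
interval is eventually mapped onto $J$, so it has positive measure.
\end{proof}

\section{Traps}\label{traps}

In this section we describe where the intervals go under a tame map. This
is a version of the well-known decomposition theorems of
Preston~\cite{Preston} and Blokh~\cite{Blokh}. We give direct proofs of
the statements we need.

A \emph{side} of a point is a germ of one-sided neighborhoods of this
point in $I$. A map $f\in\PM$ sends sides to sides. If $z$ has period $p$,
then $f^p$ sends each side of $z$ to a periodic side, and $f^{2p}$ fixes
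each periodic side and is increasing on it. We call a periodic side
\emph{attracting}, \emph{repelling} or \emph{neutral} if $f^{2p}$ moves
all its points $x\ne z$ close to $z$ toward $z$, moves all of them away
from $z$, or fixes all of them, respectively. The map $f$ preserves the
type of a side.

\begin{lemma}\label{sides}
Let $f$ be tame. Then every periodic side is attracting, repelling or
neutral, and only finitely many sides are attracting. The components of
$N(f)$ are closed and $f$ permutes them. The return map to each of them is
the identity or an involution.
\end{lemma}

\begin{proof}
Suppose that a periodic side of $z$ is of none of the three types. Then
infinitely many components of the set where $f^{2p}(x)\ne x$ accumulate at
$z$ from this side. Each of them that is close to $z$ contains no periodic
point and is attracted to one of its endpoints, and this endpoint belongs
to $N(f)$. Thus $N(f)$ has infinitely many components, a contradiction.

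It follows that a periodic point is repelling if and only if all its
periodic sides are repelling. Hence $f$ maps $N(f)$ bijectively onto
itself and permutes its components. The return map to a component is a
homeomorphism with all points periodic, so its square is the identity. The
same holds on the closure of the component, so the component is closed.
Finally, a point with an attracting side lies on the boundary of $N(f)$,
which is finite.
\end{proof}

In particular, the periods of the points of $N(f)$ are bounded. Note also
that there are only countably many repelling periodic points, and that an
orbit converging to a repelling periodic orbit must land on it. Therefore
only countably many points are asymptotic to repelling periodic orbits.

\begin{lemma}\label{cycles}
Let $f$ be tame.
\begin{enumerate}
\item[(a)] A cycle with no turning point in its interior meets $N(f)$.
\item[(b)] If some point of an interval $V$ is not asymptotically
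periodic, then $\bigcup_{n\ge0}f^n(V)$ contains all but finitely many
points of some cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The second iterate of the return map to an interval of the cycle is
strictly increasing. Either it is the identity, or one of its orbits
converges strictly monotonically to a fixed point. In both cases we find a
point of $N(f)$.

(b) If the images of $V$ were pairwise disjoint, then their lengths would
tend to zero. No point of $V$ would be asymptotically periodic, and $V$
would be wandering. Thus $f^n(V)$ meets $f^{n+q}(V)$ for some $n\ge0$ and
$q\ge1$, so $\bigcup_{k\ge n}f^k(V)$ has at most $q$ components. Its
closure is an invariant union of finitely many disjoint closed intervals,
and some of them form a cycle.
\end{proof}

A cycle is \emph{transitive} if the restriction of $f$ to it is
transitive. Such a cycle has a turning point in its interior, and it is
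the closure of the orbit of any of its subintervals. Hence distinct
transitive cycles have disjoint interiors, and there are finitely many of
them.

\begin{lemma}\label{solenoid}
Let $f$ be tame and let $S=\bigcap_mK_m$ be a solenoid. Then the lengths
of the components of $K_m$ tend to zero uniformly, $f|_S$ is conjugate to
an odometer, and $S$ contains a turning point. There are finitely many
solenoids. They are pairwise disjoint and do not meet the transitive
cycles.
\end{lemma}

\begin{proof}
The components of $S$ correspond to the nested sequences of components of
the cycles $K_m$, and $f$ acts on these sequences as an odometer. A
nondegenerate component of $S$ would be a wandering interval. This proves
the first two statements.

If the period of $K_m$ exceeds all periods in $N(f)$, then $K_m$ contains
a turning point by Lemma~\ref{cycles}(a). Hence so does $S$. Solenoids are
minimal sets, so distinct ones are disjoint, and thus there are finitely
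many of them. If $S$ meets a transitive cycle $K$, then $S\subset K$.
Since $S$ is infinite, each $K\cap K_m$ contains an interval. Then
$K\subset K_m$ for all $m$, which is impossible.
\end{proof}

Now we associate with a tame map finitely many closed invariant sets,
which we call \emph{traps}. They are of four kinds.

A \emph{periodic trap} is the orbit of a nondegenerate component of
$N(f)$. A \emph{transitive trap} is a transitive cycle.

On every periodic orbit that has an attracting side we choose a point $z$.
Let $p$ be its period. We take a small closed interval $U$ that represents
the union of the attracting sides of $z$ and satisfies $f^p(U)\subset U$.
(If $f^p$ interchanges the sides, take $U=V\cup f^p(V)$ for a small
one-sided neighborhood $V$.) Then $f^p$ is injective on $U$, all points of
$U$ converge to $z$ under $f^p$, and the intervals $U,\dots,f^{p-1}(U)$
are disjoint. Their union is an \emph{attracting trap}.

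Finally, let $S=\bigcap_mK_m$ be a solenoid. Replacing $K_m$ by
$\bigcap_nf^n(K_m)$, we may assume that $f$ maps each component of $K_m$
\emph{onto} the next one. After discarding finitely many cycles and
renumbering, we may also assume that $K_0$ contains no turning point
outside $S$, and that it is disjoint from $N(f)$, from the traps of the
first three kinds, and from the cycles chosen for the other solenoids. We
call $K_0$ a \emph{solenoidal trap}.

Each trap is a finite union of intervals. Distinct traps have disjoint
interiors, since the orbits in them behave differently. We denote the
union of all traps by $Y$.

\begin{lemma}\label{dense}
If $f$ is tame, then every interval has an image that meets $\Int Y$.
\end{lemma}

\begin{proof}
Suppose that this fails for some interval, and let $Z$ be the closure of
its orbit. Then $Z$ is invariant and disjoint from $\Int Y$. An orbit that
converges to a periodic orbit without landing on it does so along
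attracting sides, and therefore it enters $\Int Y$. There are only
countably many periodic points outside $\Int Y$. Hence only countably many
points of $Z$ are asymptotically periodic.

By Lemma~\ref{cycles}(b), $Z$ contains a cycle. It contains no solenoid,
because every solenoid meets $\Int Y$. Thus there is a cycle $K\subset Z$
that contains no cycle of a larger period. Let $p$ be its period, let
$J_0$ be one of its components, and put $F=f^p$.

Consider a chain of closed $F$-invariant subintervals of $J_0$. Suppose
that its intersection is a single point $z$. Then $F(z)=z$, and some
member $J$ of the chain contains no turning point of $F$ other than $z$.
The interval $F(J)$ is $F$-invariant and $F$ is monotone on it. So all its
points are asymptotically periodic, a contradiction. By Zorn's lemma,
there is a minimal closed $F$-invariant interval $J\subset J_0$.

Let $V\subset J$ be an interval. By Lemma~\ref{cycles}(b), the closure of
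its orbit contains a cycle. This cycle lies in $K$, so it has period $p$.
Its component in $J_0$ is an $F$-invariant subinterval of $J$, and hence
it is equal to $J$. This shows that $F|_J$ is transitive. Then the orbit
of $J$ is a transitive trap contained in $Z$, a contradiction.
\end{proof}

\section{Piecewise linear models}\label{models}

We begin by putting a measure on each trap of a tame map $f$. Fix a number
$s>\ell$.

\begin{lemma}\label{ontraps}
Let $X$ be a periodic, attracting or transitive trap. Then there are an
interval $E\subset X$ and a measure with support $X$ whose Jacobian is
constant on $E$ and equal to $s$ on $X\setminus E$. For an attracting trap
we can take $E=U$. For a transitive trap we can take $E$ with one endpoint
at a turning point of $f$ lying in $\Int X$.
\end{lemma}

\begin{proof}
In each case we apply Lemma~\ref{around}, writing $F=f^p|_{J_0}$.

For a periodic trap let $E=J_0$ be one of its components. Then $F^2$ is
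the identity, so the sum of the Lebesgue measure on $J_0$ and its image
under $F$ has Jacobian $1$.

For an attracting trap let $E=J_0=U$. By matching fundamental domains, we
conjugate $F$ to the restriction of $x\mapsto x/2$ or $x\mapsto-x/2$ to an
invariant interval. The pullback of the Lebesgue measure has Jacobian
$1/2$.

By Theorem~\ref{leo}, a transitive trap is a union of closed intervals
$J_0,\dots,J_{p-1}$ with disjoint interiors, which are mapped cyclically
onto one another and have locally eventually onto return maps. (In the
second case of that theorem use the images of the two halves. If two of
those images shared an interval, then so would the halves.) The return
maps are not monotone, so we may number the intervals in such a way that
$J_0$ has a turning point $c$ of $f$ in its interior. Then $c$ is a
turning point of $F$ as well. Since $F$ has at most $\ell^p<s^p$ laps,
Lemma~\ref{skew} applies with $a=s^p$.
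\end{proof}

\begin{lemma}\label{onsol}
A solenoidal trap $K_0$ is the support of a measure with Jacobian
$j\ge1$, where $j$ is locally constant on $K_0$ outside a countable set
that accumulates only at turning points.
\end{lemma}

\begin{proof}
Let $S=\bigcap_mK_m$ be the solenoid and let $p_m$ be the period of $K_m$.
Put $L_m=K_m\setminus K_{m+1}$. Let $D_m$ be the part of $L_m$ that lies
in the components of $K_m$ containing a turning point. Define
\[
j=(2^{m+1}\ell)^{p_m}\ \text{ on }D_m,\qquad
j=1\ \text{ on }K_0\setminus\bigcup_mD_m.
\]
Each $D_m$ is a finite union of intervals, and by Lemma~\ref{solenoid}
these sets accumulate only at turning points.

The invariant probability measure $\nu$ of the odometer $f|_S$ is
nonatomic, has support $S$, and has Jacobian $1$ on $S$. We want to extend
it to $K_0$ by Lemma~\ref{extend}. The operator in that lemma is
$Q=\sum_mQ_m$, where $Q_m=(\one_{L_m}/j)\,T_f$. The sets $K_m$ are
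invariant, so $Q_mQ_k=0$ for $k<m$. Therefore $\sum_nQ^n\nu$ is the
increasing limit, as $M\to\infty$, of
\begin{equation}\label{product}
\Big(\sum_{n\ge0}Q_0^n\Big)\Big(\sum_{n\ge0}Q_1^n\Big)\cdots
\Big(\sum_{n\ge0}Q_M^n\Big)\nu.
\end{equation}
Here the factor with index $m$ acts on a measure carried by $K_{m+1}$.

Suppose that $x\in L_m$ and $f(x)\in K_{m+1}$. Since $f(K_{m+1})=K_{m+1}$,
there is $x'\in K_{m+1}$ with $f(x')=f(x)$. The points $x\ne x'$ lie in
the same component of $K_m$, so this component contains a turning point,
and $x\in D_m$. Consequently, if $x,\dots,f^{n-1}(x)\in L_m$ and
$f^n(x)\in K_{m+1}$, then the orbit of $x$ visits $D_m$ at the times
$n-1,\ n-1-p_m,\ \dots$, that is, at least $n/p_m$ times. By~\eqref{Qn},
for every measure $\rho$ carried by $K_{m+1}$ we get
\[
\|Q_m^n\rho\|\le\ell^n(2^{m+1}\ell)^{-n}\|\rho\|=2^{-(m+1)n}\|\rho\|.
\]
Hence the norm of~\eqref{product} is at most
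$\prod_{m\ge0}(1-2^{-m-1})^{-1}<\infty$, and Lemma~\ref{extend} gives a
measure $\mu$ with Jacobian $j$ on $K_0$.

Let $V\subset K_0$ be an interval. Since $K_0$ misses $N(f)$, only
countably many points of $V$ are asymptotically periodic. By
Lemma~\ref{cycles}, the images of $V$ cover all but finitely many points
of a cycle that has a turning point in its interior. This turning point
belongs to $S$, so some image of $V$ has positive measure. Therefore
$\mu(V)>0$.
\end{proof}

\begin{theorem}\label{tame}
Every tame map $f$ is conjugate to a map that is affine on each component
of the complement of a closed countable set, whose only accumulation
points are turning points. If $f$ is not infinitely renormalizable, then
this set can be taken finite.
\end{theorem}

\begin{proof}
Let $\nu$ be the sum of the measures given by Lemmas~\ref{ontraps}
and~\ref{onsol}. Its support is $Y$. Extend its Jacobian $j$ to $I$ by
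setting $j=s$ outside $Y$. For $Q=(\one_{I\setminus Y}/j)\,T_f$,
formula~\eqref{Qn} gives
\begin{equation}\label{sum}
\|Q^n\nu\|\le(\ell/s)^n\|\nu\|.
\end{equation}
By Lemma~\ref{extend}, $\nu$ extends to a measure $\mu$ with Jacobian $j$
on $I$. By Lemma~\ref{dense}, every interval has an image of positive
measure, so $\mu$ has full support. Normalize $\mu$ and apply
Lemma~\ref{slope}. The discontinuities of $j$ accumulate only at turning
points, and there are finitely many of them if there are no solenoidal
traps.
\end{proof}

For the converse we need one more observation.

\begin{lemma}\label{PLtame}
Every piecewise linear map $g$ is tame.
\end{lemma}

\begin{proof}
In view of Theorem~\ref{MMS}, we only have to look at $N(g)$. Let $B$
consist of $0$, $1$ and the break points, and let $W$ be the interior of
the set of points whose orbits avoid $B$. The map $g$ sends components of
$W$ into components of $W$, and all its iterates are affine on each of
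them.

Let $z\in N(g)$ have period $p$. On some periodic side of $z$ the slope of
$G=g^{2p}$ belongs to $(0,1]$. Thus $z$ lies in the closure of a component
$M$ of $W$ such that $G(M)\subset M$ and $G$ has this slope on $M$.
Suppose that no component in the orbit of $M$ has an endpoint in $B$. Then
the first $2p$ images of a slightly larger open interval
$M'\supset\overline M$ avoid $B$. So $G$ is affine on $M'$ and
$G(M')\subset M'$. This gives $M'\subset W$, a contradiction.

Hence the periodic orbit of the component $M$ contains a component with an
endpoint in $B$, and there are only finitely many possibilities for $M$.
The periodic points in $\overline M$ form either the single point $z$ or
an interval contained in $N(g)$. Therefore $N(g)$ is a finite union of
connected sets.
\end{proof}

We are ready for the main theorem.

\begin{theorem}\label{main}
A map $f\in\PM$ is topologically conjugate to a piecewise linear map if
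and only if it has no wandering intervals, the set $N(f)$ has finitely
many components, and $f$ is not infinitely renormalizable. In particular,
a nonconstant real analytic map $f:I\to I$ is conjugate to a piecewise
linear map if and only if it is not infinitely renormalizable.
\end{theorem}

\begin{proof}
The conditions are sufficient by Theorem~\ref{tame}, and necessary by
Lemma~\ref{PLtame} and Theorem~\ref{MaT}. Now let $f$ be real analytic and
nonconstant. By Theorem~\ref{MMS}, it has no wandering intervals, and some
iterate $f^n$ fixes every point of $N(f)$. Either $f^n$ has finitely many
fixed points, or it is the identity and $N(f)=I$. Thus $f$ is tame.
\end{proof}

\begin{remark}\label{smooth}
The same argument shows that a $C^\infty$ map without flat critical points
is conjugate to a piecewise linear map if and only if it is not infinitely
renormalizable and the set of fixed points of each of its iterates has
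finitely many components.
\end{remark}

\begin{remark}\label{countable}
By Theorem~\ref{tame}, Ulam's question has a positive answer for all
nonconstant real analytic maps once we let the pieces accumulate at the
turning points.
\end{remark}

\section{Polynomials}\label{poly}

The construction adds at most two break points for each trap. To get the
best possible bound for polynomials, we will pay for every new break point
with a complex critical point.

We use the following classical facts about a polynomial of degree $d\ge2$
(see~\cite{Milnor}). Its bounded Fatou components are simply connected. An
orbit that converges to a parabolic periodic orbit without landing on it
lies in the basin of that orbit. Every periodic cycle of components of an
attracting or parabolic basin contains a critical point. On such a
component, the iterates of the return map converge to the periodic point
uniformly on compact sets.

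\begin{theorem}\label{count}
Let $f:I\to I$ be a polynomial of degree $d\ge2$ that is not infinitely
renormalizable. Then $f$ is conjugate to a piecewise linear map with at
most $2d-1$ pieces.
\end{theorem}

\begin{proof}
The map $f$ is tame, and all its traps are transitive or attracting. Call
a point \emph{new} if it is not $0$, $1$ or a turning point. There are at
most $d-1$ turning points. So it is enough to arrange that the Jacobian
$j$ in the proof of Theorem~\ref{tame} has at most $d-1$ new
discontinuities. These can occur only at the endpoints of the intervals
$E$ from Lemma~\ref{ontraps}.

A transitive trap $X$ contributes at most one new endpoint. We charge it
to the turning point in $\Int X$ that is the other endpoint of $E$. This
critical point is not in the basin of a periodic orbit, because it is a
limit of points whose orbits are dense in $X$.

Consider a periodic orbit of period $p$ with an attracting side. If it
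contains a turning point, choose this point as $z$. It has only one
periodic side, so it is an endpoint of $U$. We charge the other endpoint
of $U$ to $z$.

Assume now that the orbit contains no turning point. Then all sides of its
points are periodic. Each attracting side, with the periodic point
removed, lies in a periodic component of an attracting or parabolic basin.
We choose $z$ so that for an attracting side of $z$ this component
$\Omega$ contains a critical point. If $\Omega$ contains at least two
critical points, counted with multiplicity, then we charge the two
endpoints of $U$ to them.

Otherwise $\Omega$ contains a single critical point $\gamma$, which is
simple. The domain $\Omega$ is simply connected and symmetric with respect
to $\R$, so $\gamma$ is real and $\Omega\cap\R$ is an interval. Put
$c=\gamma$ if $\gamma\in I$, and otherwise let $c$ be the endpoint of $I$
nearest to $\gamma$. Then $c\in\Omega$, and $c$ is not new. If $c=z$, then
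$z$ is an endpoint of $I$, and so of $U$.

If $c\ne z$, take $U$ so small that $c\notin U$, and replace $E=U$ by the
smallest interval $E'$ containing $U$ and $c$. The closure of
$E'\setminus U$ is a compact subset of $\Omega\cap I$. The set
$\Omega\cap I$ is invariant for $f^{2p}$, and all its points that are
close to $z$ belong to $U$. Therefore $f^k(E')\subset U$ for some $k$. All
points of $E'$ converge to $z$ under $f^{2p}$. So $E'\setminus U$ shares
no interval with $Y$, or with the sets $E'$ of other periodic orbits. Thus
we are free to give $j$ on $E'\setminus U$ the value that it has on $U$.
In both cases $c=z$ and $c\ne z$ at most one new endpoint is left, and we
charge it to $\gamma$.

Choose $k$ that works for all intervals $E'$. An orbit segment that stays
outside $Y$ can visit those intervals only during its last $k$ steps.
Hence the change of $j$ multiplies the bound~\eqref{sum} by at most a
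constant, and the proof of Theorem~\ref{tame} remains valid.

Different traps have been charged to different critical points, and no
critical point has been charged more than its multiplicity. So there are
at most $d-1$ new discontinuities.
\end{proof}

\begin{remark}\label{quadratic}
In particular, a map $x\mapsto ax(1-x)$ with $0<a\le4$ either has a
piecewise linear model with at most three pieces, or has no piecewise
linear model. By Lyubich's theorem~\cite{Lyubich}, the infinitely
renormalizable parameters have Lebesgue measure zero, so the first
possibility holds for almost every $a$.
\end{remark}

\section{Examples}\label{examp}

A periodic orbit that attracts from one side and repels from the other
forces a break point. For instance, the map $ax(1-x)$ with $a=1+\sqrt8$
has such an orbit of period~$3$, and so it needs three pieces. We will
produce $d-1$ such orbits in degree $d$.

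\begin{lemma}\label{center}
For every $d\ge2$ there is a real polynomial of degree $d$ with $d-1$
distinct real critical points that are periodic, with distinct odd prime
periods.
\end{lemma}

\begin{proof}
We use the real form of Thurston's realization theorem
(see~\cite[Sections~2 and~4]{BMS}). Let $\sigma$ be a self-map of a finite
set $P\subset I$ containing $0$ and $1$. Assume that $\sigma$ maps
$\{0,1\}$ into itself and has different values at adjacent points. Assume
also that the ``connect the dots'' map of $\sigma$ has $d$ laps, that its
turning points are periodic, and that their orbits make up
$P\setminus\{0,1\}$. The theorem says that then $\sigma$ is realized by a
real polynomial of degree $d$, whose critical points correspond to the
turning points.

Let $H$ be the map with $H(0)=0$ and $d$ affine laps, each mapped onto
$I$. Its turning points are $c_i=i/d$. The point $e_i=H^2(c_i)$ is a fixed
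endpoint of $I$. Let $\tau_i$ be the inverse branch of $H$ that fixes
$e_i$, and let $\beta_i$ be an inverse branch of $H^2$ that sends $e_i$ to
$c_i$. The fixed point of the contraction $\beta_i\circ\tau_i^{p-2}$ tends
to $c_i$ as $p\to\infty$. If $p$ is a large prime, then this point has
period $p$, and its orbit is close to the compact set
\[
\{c_i,H(c_i),e_i\}\cup\{\tau_i^n(c_i):n\ge1\}.
\]
This set contains no turning point other than $c_i$.

Hence we can find periodic orbits $O_1,\dots,O_{d-1}$ of distinct odd
prime periods such that the point $x_i$ of $\bigcup_kO_k$ nearest to $c_i$
belongs to $O_i$ and is very close to $c_i$. This point is unique, because
$H$ is injective on periodic points and symmetric near $c_i$. For
$P=\{0,1\}\cup\bigcup_kO_k$ and $\sigma=H|_P$, the turning points of the
connect the dots map are exactly $x_1,\dots,x_{d-1}$. Thus the realization
theorem applies.
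\end{proof}

\begin{theorem}\label{sharp}
For every $d\ge2$ there is a polynomial $f:I\to I$ of degree $d$ that is
not infinitely renormalizable, such that every piecewise linear map
conjugate to $f$ has at least $2d-1$ pieces.
\end{theorem}

\begin{proof}
Take the polynomial from Lemma~\ref{center}, with periods
$p_1,\dots,p_{d-1}$. By a real affine conjugacy we make it centered, with
leading coefficient $\pm1$. Its hyperbolic component in the space of such
real polynomials is parametrized by the multipliers of the $d-1$
attracting orbits, which range independently over $(-1,1)$
(see~\cite{MilnorHyp}). So for every $\rho\in(0,1)$ there is a polynomial
$f_\rho$ in this component that has real orbits of periods
$p_1,\dots,p_{d-1}$, all with multiplier $\rho$.

The connectedness locus is compact. Along a sequence $\rho\to1$, the
polynomials $f_\rho$ converge to a real polynomial $f$ of degree $d$, and
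points of the attracting orbits converge to real points $z_i$ with
$f^{p_i}(z_i)=z_i$ and $(f^{p_i})'(z_i)=1$. Suppose that $z_i$ is fixed.
Then $f'(z_i)=1$, since $p_i$ is odd. For $\rho$ close to $1$ the orbit of
period $p_i$ then lies in an interval on which $f_\rho$ is increasing,
which is impossible. Thus $z_i$ has period $p_i$, and $f$ has $d-1$
distinct parabolic orbits.

The multipliers are equal to $1$, so different attracting petals at $z_i$
belong to different cycles of Fatou components. Each such cycle contains a
critical point. Therefore each $z_i$ has exactly one petal, and its orbit
attracts exactly one critical point. The first statement means that
$(f^{p_i})''(z_i)\ne0$, so $z_i$ has one attracting and one repelling
side. The second one implies that the critical points are simple and, by
symmetry, real.

Let $[u,v]$ be the smallest interval that contains all real points with
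bounded orbits. It contains $f(u)$, $f(v)$ and the critical values, so it
is invariant. It follows that $f(u),f(v)\in\{u,v\}$, since otherwise some
points outside $[u,v]$ would have bounded orbits. Thus the orbits of the
points $z_i$, whose periods are at least $3$, lie in $(u,v)$. So do the
critical points, because basins are open. Rescale $[u,v]$ to $I$. Then $f$
has $d-1$ turning points, and all of them are asymptotically periodic. By
Lemma~\ref{solenoid}, $f$ is not infinitely renormalizable.

Let $g$ be a piecewise linear map conjugate to $f$. It has $d-1$ turning
points. It also has $d-1$ periodic orbits that contain no turning points
and whose points have one attracting and one repelling side. Each of those
orbits contains a break point, since otherwise the return map would be
affine near the periodic point and both sides would be of the same type.
Hence $g$ has at least $2d-2$ break points, and so at least $2d-1$ pieces.
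\end{proof}

\end{document}
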